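\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\cE}{\mathcal{E}}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}[defn]{Remark}
\newtheorem{assumption}[defn]{Assumption}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}

\title{Completeness of Oseledets spaces for transport noise\\ with applications to the decay of passive scalars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
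\maketitle

\begin{abstract}
A diffusing scalar stirred by a time-dependent incompressible flow can decay faster than any exponential. This is not expected for random flows, but the known lower bounds concern the leading Lyapunov exponent and initial data chosen independently of the flow. We study white-in-time flows with finitely many real-analytic modes, on a closed manifold of any dimension $d\ge2$. For all diffusivities outside a set of Hausdorff dimension zero, we prove that every Lyapunov exponent is finite and that the exponents obey Weyl's law with a power-saving remainder. If the flow also satisfies an explicit open condition of approximate isotropy, we prove that the Oseledets spaces span $L^2$. Moreover, almost surely no nonzero initial datum decays superexponentially, even if it is chosen with full knowledge of the flow.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

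\section{Introduction}

Consider a passive scalar $u$ on a closed connected real-analytic Riemannian manifold $M$ of dimension $d\ge 2$, evolving according to
\begin{equation}\label{eq:main}
du_t=(\kappa\Delta u_t+\sigma_0\cdot\nabla u_t)\,dt+\sum_{j=1}^n\sigma_j\cdot\nabla u_t\circ dW^j_t .
\end{equation}
Here $\kappa>0$ is the diffusivity, $W$ is a two-sided Brownian motion in $\R^n$, and $\sigma_0,\dots,\sigma_n$ are real-analytic divergence-free vector fields. Models of this kind go back to Kraichnan \cite{Kra68}. The solution operators are compact on $L^2(M)$, so the multiplicative ergodic theorem provides Lyapunov exponents
\[
0=\lambda_1\ge\lambda_2\ge\dots\ge-\infty,
\]
and a finite-dimensional random \emph{Oseledets space} for each finite value among them. The exponent $\lambda_1$ belongs to the constants, and $\lambda_2$ is the leading exponent for mean-zero scalars.

The ergodic theorem does not say that any $\lambda_k$ with $k\ge2$ is finite. Even when all of them are, it leaves room for a random subspace of initial data with
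\begin{equation}\label{eq:super}
\lim_{t\to\infty}\frac1t\log\|u_t\|_{L^2}=-\infty .
\end{equation}
The first goal of this paper is to locate all the exponents. The second and main goal is to show that the subspace \eqref{eq:super} is trivial and that the Oseledets spaces are complete.

Let $0=\nu_1<\nu_2\le\dots$ be the eigenvalues of $-\Delta$, so that $\nu_k$ is of order $k^{2/d}$. For a vector field $\sigma$, let $\tilde\sigma$ be its lift to $T^*M$, that is, the Hamiltonian vector field of $(x,\xi)\mapsto\langle\xi,\sigma(x)\rangle$. It describes how the flow of $\sigma$ moves wave vectors.

\begin{thm*}
There is a set $\mathcal N\subset(0,\infty)$ of Hausdorff dimension zero such that the following holds for every $\kappa\in(0,\infty)\setminus\mathcal N$.
\begin{enumerate}
\item All the exponents are finite, and $\lambda_k=-\kappa\nu_k+O\big(k^{\frac{3}{2d}}\sqrt{\log k}\big)$ as $k\to\infty$.
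\item Suppose in addition that
\begin{equation}\label{eq:iso}
\big|\tilde\sigma_0|\xi|^{1-d}\big|+\frac12\sum_{j=1}^n\tilde\sigma_j^2|\xi|^{1-d}<0\qquad\text{for all }(x,\xi)\in T^*M,\ \xi\neq0 .
\end{equation}
Then, almost surely, the Oseledets spaces span a dense subspace of $L^2(M)$, and for every $u_0\in L^2(M)\setminus\{0\}$ the limit $\lim_{t\to\infty}t^{-1}\log\|u_t\|_{L^2}$ is one of the numbers $\lambda_k$.
\end{enumerate}
\end{thm*}

The null set in part 2 does not depend on $u_0$. Condition \eqref{eq:iso} does not involve $\kappa$ and is open in the $C^2$ topology of the vector fields. It holds for isotropic flows on spheres, and for Kraichnan flows on tori whose modes are spread evenly enough over directions; see Section \ref{sec:examples}. We do not know whether $\mathcal N$ is empty, nor whether \eqref{eq:iso} can be dropped from part 2.

\medskip
\textbf{Why completeness? }
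Pierrehumbert \cite{Pie94} observed that a stirred scalar settles into recurrent patterns, which he called strange eigenmodes. For a random flow, the Oseledets spaces are the mathematical form of these patterns. Completeness asks whether they account for all solutions, as eigenfunctions do for the heat equation.

For steady flows the answer is yes, by classical spectral theory \cite{Agm65}. In one space dimension, time-dependent parabolic equations can be treated by counting zeros \cite{CLM95}. In higher dimensions, constructions of strange eigenmodes such as \cite{LH04} rely on large gaps in the spectrum of the Laplacian, and without such gaps Floquet theory for parabolic equations can break down; see \cite{Kuc93,Zel14}. For advection and diffusion by a bounded drift, the general lower bound on a solution is only doubly exponential \cite{Poo96,MD18}. Rowan \cite{Row25} constructed incompressible flows with superexponentially decaying solutions, including a spatially smooth one on $\mathbb T^4$. Such solutions depend on cancellations between the datum and the flow. To exclude them for a random flow, one must therefore allow data that depend on the noise.

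\medskip
\textbf{Previously on random passive scalars. }
The numerical study \cite{MD18} suggests that decay is exponential, and superexponential decay is not expected for generic flows \cite[Section 1.3]{HPRY24}. Building on \cite{HR23}, Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY24} proved that the leading exponent is finite when the velocity solves the two-dimensional Navier--Stokes equations with non-degenerate forcing. Unique ergodicity of the associated projective process is shown in \cite{PR26}. For \eqref{eq:main}, Chemnitz and Chemnitz \cite{CC25} obtained a lower bound that is uniform in $\kappa$ for a four-mode flow on $\mathbb T^2$ and a twelve-mode flow on $\mathbb T^3$. Stacy \cite{Sta26} treats general sets of forced modes on $\mathbb T^2$. In comparison with these works,
\begin{itemize}
\item we control the entire Lyapunov spectrum, with the sharp leading constant;
\item we need no non-degeneracy, homogeneity or restriction on the dimension for this;
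\item under \eqref{eq:iso} we treat all initial data at once, whereas the earlier lower bounds hold for each fixed datum outside a null set that depends on it.
\end{itemize}
To our knowledge, completeness was not known for any mixing flow of the form \eqref{eq:main}. Our constants depend on $\kappa$, so we do not address the Batchelor scale conjecture, which is the subject of \cite{CC25,Sta26}.

\medskip
\textbf{How does the proof work? }
For part 1 we regard the noise amplitude as a complex parameter and use subharmonicity, an idea of Herman \cite{Her83}. The main point is an upper bound on volume growth for complex amplitudes that is sharp to leading order. We obtain it by passing to a frame driven by a fast Ornstein--Uhlenbeck process. Conjugacies of this type are familiar from random dynamical systems \cite{IS01}.

For part 2 we study the projection $Q$ onto the orthogonal complement of all the Oseledets spaces. Part 1 shows that $Q$ is sparse: on average it contains at most $O(L^{d-1}\log L)$ of the roughly $L^d$ modes of frequency below $L$. Diffusion acts on projections by Brockett's double bracket flow \cite{Bro91}, and can only move $Q$ towards higher frequencies. Under \eqref{eq:iso}, the noise moves a sparse $Q$ in the same direction. Here negative powers of $|\xi|$ serve as Lyapunov functions, in the spirit of \cite{BS88,GGM24}. Since $Q$ is stationary, it must have finite energy, and this forces $Q=0$.

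\medskip
\textbf{Content of the paper. }
Section \ref{sec:compendium} gathers the known results that we use. Part 1 of the theorem is proved in Section \ref{sec:weyl}, with two auxiliary estimates deferred to Section \ref{sec:aux}. Part 2 is proved in Section \ref{sec:complete}, which ends with examples.

\medskip
\textbf{Frequently used notation. }
We work in the complex Hilbert space $H=L^2(M)$. The equation is real, so the statements for real scalars follow. We put $A=1-\Delta$ and $\Lambda=A^{1/2}$, and fix a real orthonormal basis $(e_k)$ with $Ae_k=\mu_ke_k$, $\mu_k=1+\nu_k$. We write
\[
\cE_k=\mu_1+\dots+\mu_k,\qquad B_j=\sigma_j\cdot\nabla .
\]
Vector fields are identified with first-order operators; the real divergence-free ones are skew-symmetric. Projections are always orthogonal, and inequalities between operators are meant in the sense of quadratic forms. For a projection $Q$ and $f\ge0$ we set $\tr(f(\Lambda)Q)=\sum_kf(\sqrt{\mu_k})\langle Qe_k,e_k\rangle\in[0,\infty]$. The $k$-th exterior power is denoted by $\wedge^k$. The symbol $\lesssim$ denotes an inequality up to a constant that does not depend on $k$.

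\section{A compendium on the solution cocycle}\label{sec:compendium}

Put $z=\kappa^{-1/2}$. After replacing $u_t$ by $e^{-t}u_{t/\kappa}$ and rescaling $W$, equation \eqref{eq:main} becomes
\begin{equation}\label{eq:norm}
du_t=(-A+z^2B_0)u_t\,dt+z\sum_{j=1}^nB_ju_t\circ dW^j_t .
\end{equation}
We work with \eqref{eq:norm} from now on. In this section $z\in\R$ is fixed, and $\theta_t$ denotes the ergodic Wiener shift.

The transport part of \eqref{eq:norm} is solved by composition with a stochastic flow of volume-preserving diffeomorphisms, hence by unitary operators $\Phi_t$. Conjugation by $\Phi_t$ turns \eqref{eq:norm} into $\partial_tw=-\Phi_t^{-1}A\Phi_tw$. For each path this is a classical parabolic equation with a self-adjoint generator, which gives the following standard facts.

\begin{prop}\label{prop:cocycle}
\textnormal{(see \cite[Chapter 4]{Kun90} and \cite[Section 2.3]{Arn98} for the flow)}
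Outside a shift-invariant null set, the solution operators $U_{s,t}$ of \eqref{eq:norm} are defined for all $s\le t$ and satisfy $U_{s,t}=U_{r,t}U_{s,r}$ and $U_{s+h,t+h}=U_{s,t}\circ\theta_h$. They depend only on the increments of $W$ on $[s,t]$, and map $H$ into $C^\infty(M)$ if $s<t$. Moreover:
\begin{enumerate}
\item[a)] Let $\psi_t=U_{0,t}u^1\wedge\dots\wedge U_{0,t}u^k$, and let $P_t$ project onto the span of the factors. For $t>0$, as long as $\psi_t\ne0$,
\begin{equation}\label{eq:volume}
\frac{d}{dt}\log\|\psi_t\|=-\tr(AP_t)\le-\cE_k .
\end{equation}
\item[b)] For $v\in H$, the path $v_s=U_{s,0}^*v$ is continuous on $(-\infty,0]$, and $\frac d{ds}\|v_s\|^2=2\langle Av_s,v_s\rangle$ for $s<0$.
\item[c)] The operators $U^*_{-t,-s}$ are the solution operators of \eqref{eq:norm} with $\sigma_0$ replaced by $-\sigma_0$ and $W_t$ by $W_{-t}$.
\end{enumerate}
\end{prop}

The operators $U_{s,t}$ are compact contractions, so the multiplicative ergodic theorem applies to them and to their adjoints.

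\begin{thm}\label{thm:met}
\textnormal{(see \cite{Rue82} and \cite{GQ15})}
There are deterministic decay rates $\ell_1\le\ell_2\le\dots\le\infty$ with
\[
\ell_1+\dots+\ell_k=-\lim_{t\to\infty}\frac1t\,\E\log\|\wedge^kU_{0,t}\| .
\]
Almost surely, for every $u\in H$ the limit $-\lim_{t\to\infty}t^{-1}\log\|U_{0,t}u\|$ exists, and is one of the $\ell_k$ or $\infty$.

Call $k$ a \emph{gap index} if $\ell_k<\ell_{k+1}$. For such $k$, almost surely and for every $t$, the space
\[
\sS_k(t)=\Big\{v\in H:\ \limsup_{s\to-\infty}\frac1{|s|}\log\|U_{s,t}^*v\|\le-\ell_{k+1}\Big\}
\]
is closed and has codimension $k$. The spaces $\sF_k(t)=\sS_k(t)^\perp$ are measurable and satisfy $U_{s,t}\sF_k(s)=\sF_k(t)$. The space $\sF_k(0)$ is the sum of the Oseledets spaces belonging to $\ell_1,\dots,\ell_k$, and the $k$-dimensional volume on it decays at the exponential rate $\ell_1+\dots+\ell_k$.
\end{thm}

The exponents of \eqref{eq:main} are $\lambda_k=\kappa(1-\ell_k)$. By \eqref{eq:volume}, which is the trace formula used in \cite{CF85}, the \emph{deficit}
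\begin{equation}\label{eq:deficit}
D_k(z):=\ell_1+\dots+\ell_k-\cE_k
\end{equation}
is nonnegative. By Proposition \ref{prop:cocycle}\,c), the $\ell_k$ do not change if $\sigma_0$ is replaced by $-\sigma_0$.

Let $\mathcal S^m$ be the Fr\'echet space of smooth functions on $[1,\infty)$ with $|f^{(j)}(\rho)|\le C_j\rho^{m-j}$ for all $j\ge0$. Let $\Psi^m$ be the pseudodifferential operators of order $m$ and type $(1,0)$ on $M$.

\begin{prop}\label{prop:pdo}
\textnormal{(see \cite{Hor68}, \cite[Chapter XII]{Tay81} and \cite[Section 18.1]{Hor85})}
\begin{enumerate}
\item $\sqrt{\mu_k}=c_Mk^{1/d}+O(1)$ for a constant $c_M>0$.
\item The map $f\mapsto f(\Lambda)$ is continuous from $\mathcal S^m$ to $\Psi^m$, and $f(\Lambda)$ has principal symbol $f(|\xi|)$.
\item The map $F\mapsto[F,B_j]$ is continuous on $\Psi^m$, and acts on principal symbols as $-\tilde\sigma_j$.
\item \textnormal{(Sharp G\aa rding inequality)} Let $F$ range over a bounded set of symmetric operators in $\Psi^m$, with principal symbols that are nonpositive for $|\xi|\ge1$. Then $F\le C\Lambda^{m-1}$ with a uniform constant $C$.
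\end{enumerate}
Principal symbols are understood modulo order $m-1$, with remainders that are bounded on bounded sets.
\end{prop}

\section{A Weyl law for the Lyapunov exponents}\label{sec:weyl}

\begin{thm}\label{thm:weyl}
There is a set $\mathcal Z\subset(0,\infty)$ of Hausdorff dimension zero such that, for every $z\in(0,\infty)\setminus\mathcal Z$,
\begin{equation}\label{eq:weylsum}
0\le D_k(z)\le C(z)\,k^{1+\frac1d}\log k\qquad\text{for all }k\ge2 .
\end{equation}
For such $z$, all the $\ell_k$ are finite and $\ell_k=\mu_k+O\big(k^{\frac3{2d}}\sqrt{\log k}\big)$.
\end{thm}

This gives part 1 of the theorem in the introduction, with $\mathcal N=\{z^{-2}:z\in\mathcal Z\}$. For the proof we fix $z_*>1$ and work in the rectangle
\[
\mathcal O=\{z\in\C:\ |\re z|<z_*,\ |\im z|<y_*\},
\]
where $y_*\in(0,1]$ is chosen small below. Constants may depend on $z_*$.

\subsection{The equation in a moving frame}

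For $r\in\R^n$ let $\Theta(r)=\exp(-\sum_{j=1}^nr_jB_j)$. This unitary operator is the composition with a volume-preserving diffeomorphism that is real-analytic in $(r,x)$. Define
\[
A(r)=\Theta(r)A\Theta(r)^{-1},\qquad B_j(r)=\Theta(r)B_j\Theta(r)^{-1},\qquad \bar B_j(r)=\int_0^1B_j(sr)\,ds .
\]
Duhamel's formula gives $\partial_{r_j}\Theta(r)=-\bar B_j(r)\Theta(r)$. The $B_j(r)$ are divergence-free vector fields, and $A(r)=1-\operatorname{div}(G(r)\nabla\,\cdot)$ for a symmetric tensor $G(r)$ with $G(0)=\mathrm{Id}$.

Since $M$ is compact, there is $r_*>0$ such that $G(r)$ and the $B_j(r)$ extend holomorphically to a neighbourhood of $\{r\in\C^n:|r|\le r_*\}$, with all derivatives in $(r,x)$ bounded. This is the only place where analyticity is used. The extended vector fields are still divergence-free. As $G$ is real for real $r$, we have, after shrinking $r_*$,
\begin{equation}\label{eq:G}
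\re G(r)\ge\tfrac12\mathrm{Id},\qquad |\re G(r)-G(\re r)|\lesssim|\im r|^2 .
\end{equation}

Let $\varepsilon=r_*/(2z_*+2)$. Fix $\chi\in C_c^\infty(\R^n;\R^n)$ with $|\chi|\le2\varepsilon$ and $\chi(R)=R$ for $|R|\le\varepsilon$. Given $\tau\in(0,1]$, let
\[
dR_t=-\tau^{-1}R_t\,dt+dW_t,\qquad R_0=0,\qquad\text{so that}\qquad\E|R_t|^2\le n\tau/2 .
\]
For $z\in\mathcal O$ and $R\in\R^n$ we write $r=z\chi(R)$, and define the divergence-free vector fields
\begin{align*}
Y_j(z,R)&=zB_j(r)-z\sum_{i=1}^n\partial_j\chi^i(R)\,\bar B_i(r),\qquad j=1,\dots,n,\\
K(z,R)&=z^2B_0(r)+\frac z\tau\sum_{i,j=1}^nR^j\,\partial_j\chi^i(R)\,\bar B_i(r)+\frac12\sum_{j=1}^n\partial_{R^j}Y_j(z,R).
\end{align*}
They are holomorphic in $z$ and real for real $z$. For fixed $\tau$ they are bounded in $(z,R)$. Decompose $Y_j=Y_j'+S_j$, where $Y'_j=\re Y_j$ is skew-symmetric and $S_j=i\im Y_j$ is symmetric.

For $|R|\le\varepsilon$ we have $Y_j=z(B_j(r)-\bar B_j(r))$, so both $Y_j$ and $\partial_zY_j$ are $O(|R|)$ there. Hence, for every $m$ and uniformly in $z$, $R$ and $\tau$,
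\begin{equation}\label{eq:sizes}
\|Y_j'\|_{C^m}\lesssim1,\qquad\|S_j\|_{C^m}\lesssim y_*\min\{|R|,1\},\qquad\|K\|_{C^m}\lesssim1+\frac{|R|}\tau .
\end{equation}
With all coefficients evaluated at $(z,R_t)$, we consider the It\^o equation
\begin{equation}\label{eq:frame}
dv_t=\Big(-A(r_t)+\frac12\sum_jY_j^2+K\Big)v_t\,dt+\sum_jY_jv_t\,dW^j_t .
\end{equation}

\begin{lemma}\label{lem:frame}
Let $y_*$ be small enough, independently of $\tau$, and let $v_0\in C^\infty(M)$.
\begin{enumerate}
\item For every $z\in\mathcal O$, equation \eqref{eq:frame} has a unique solution $v_t(z)$. It is continuous in time with values in every Sobolev space.
\item For every $T>0$, the field $z\mapsto v_T(z)\in H$ has a version that is almost surely holomorphic on $\mathcal O$. The supremum of $\|v_T(z)\|$ over any compact subset of $\mathcal O$ is integrable.
\item If $z\in\mathcal O$ is real, then $v_t(z)=\Theta(z\chi(R_t))U_{0,t}v_0$.
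\end{enumerate}
\end{lemma}

\begin{proof}
\textit{1.} If $Y=Y'+S$ with $Y'$ skew-symmetric and $S$ symmetric, then
\begin{equation}\label{eq:cancel}
\re\langle Y^2v,v\rangle+\|Yv\|^2=2\|Sv\|^2+\langle[S,Y']v,v\rangle .
\end{equation}
For $Y=Y_j$, the right-hand side is at most $Cy_*\langle Av,v\rangle$, by \eqref{eq:sizes}. In view of \eqref{eq:G}, equation \eqref{eq:frame} is therefore coercive on $H^1\subset H\subset H^{-1}$ when $y_*$ is small, uniformly in $z\in\mathcal O$. The variational theory \cite{KR81} gives existence, uniqueness and the energy estimate. Conjugation by $\Lambda^s$ only adds terms of lower order, so the same holds in every Sobolev space.

\textit{2.} We differentiate in the parameter in the mean-square sense, as in \cite[Chapter 2]{Kry80}. The quotient $h^{-1}(v(z+h)-v(z))$ solves \eqref{eq:frame} at the parameter $z+h$, with zero initial value and with forcing terms given by the difference quotients of the coefficients applied to $v(z)$. The coefficients are holomorphic in $z$, uniformly in $R$. By the energy estimate, the quotient converges as $h\to0$ in $\C$. So $z\mapsto v_T(z)$ is holomorphic with values in $L^2(\Omega;H)$. By Cauchy's estimates, its local Taylor series converge absolutely in this space, and hence almost surely. They define the required version.

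\textit{3.} Apply the Stratonovich chain rule to $v_t=\Theta(r_t)U_{0,t}v_0$, using $\partial_{r_j}\Theta=-\bar B_j\Theta$ and
\[
dr^i_t=z\sum_j\partial_j\chi^i(R_t)\circ(dW^j_t-\tau^{-1}R^j_t\,dt).
\]
The noise term is $\sum_jY_jv_t\circ dW^j_t$, with It\^o correction $\frac12\sum_j(Y_j^2+\partial_{R^j}Y_j)v_t\,dt$. The remaining terms are $-A(r_t)$ and the first two terms of $K$. Thus $v$ solves \eqref{eq:frame}.
\end{proof}

\subsection{Volume growth for complex amplitudes}

Fix $k$, and put $N=\sqrt{\mu_k}$ and $\tau=1/N$. Let $v^1,\dots,v^k$ solve \eqref{eq:frame} with initial values $e_1,\dots,e_k$, and let $\psi_t(z)=v^1_t\wedge\dots\wedge v^k_t$.

\begin{prop}\label{prop:upper}
If $y_*$ is small enough, there is $C_1>0$ such that, for all $k\ge1$, $T>0$ and $z\in\mathcal O$,
\[
\frac1T\,\E\log\|\psi_T(z)\|\le-\cE_k+C_1kN .
\]
\end{prop}

\begin{proof}
We may assume that $\psi_T\neq0$ almost surely, since otherwise the left-hand side is $-\infty$. A linear relation between the $v^a$ persists once it holds, so $\psi_t\ne0$ for all $t\le T$. Let $P=P_t$ project onto the span of $v^1_t,\dots,v^k_t$.

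For an operator $F$, let $F^\wedge$ denote its action as a derivation on $\wedge^kH$. The process $\psi$ solves \eqref{eq:frame} with $A(r),K,Y_j$ replaced by $A(r)^\wedge,K^\wedge,Y_j^\wedge$. The map $F\mapsto F^\wedge$ preserves commutators and adjoints. For $\hat\psi=\psi/\|\psi\|$ and symmetric $S$ we have
\[
\langle F^\wedge\hat\psi,\hat\psi\rangle=\tr(PF),\qquad\|S^\wedge\hat\psi\|^2-\langle S^\wedge\hat\psi,\hat\psi\rangle^2=\|(1-P)SP\|_{HS}^2 .
\]
It\^o's formula and \eqref{eq:cancel} now give
\[
d\log\|\psi_t\|=\Big(\re\tr\big(P(K-A(r))\big)+\sum_j\|(1-P)S_jP\|^2_{HS}+\frac12\sum_j\tr\big(P[S_j,Y_j']\big)\Big)dt+d\mathcal M_t,
\]
where $d\mathcal M_t=\sum_j\tr(PS_j)\,dW^j_t$. Both $\|(1-P)S_jP\|^2_{HS}$ and $k^{-1}\tr(PS_j)^2$ are at most $\tr(PS_j^2)$. Therefore
\begin{equation}\label{eq:logpsi}
\log\|\psi_T\|\le\Big(\mathcal M_T-\frac1k\langle\mathcal M\rangle_T\Big)-\int_0^T\tr(P_t\mathcal A_t)\,dt,
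\end{equation}
where $\mathcal A$ is the symmetric operator
\[
\mathcal A=1-\operatorname{div}\big(\re G(r)\nabla\,\cdot\big)-2\sum_jS_j^2-i\im K-\frac12\sum_j[S_j,Y_j'] .
\]
The process $\exp\big(\frac2k(\mathcal M-\frac1k\langle\mathcal M\rangle)\big)$ is a positive local martingale. By Jensen's inequality, the first term on the right of \eqref{eq:logpsi} has nonpositive expectation.

It remains to bound $\tr(P\mathcal A)$ from below. We have $|\im r|\lesssim y_*\min\{|R|,1\}$. Hence \eqref{eq:G} and \eqref{eq:sizes} give
\[
\mathcal A\ge(1-\eta)A(\re r)-iX\cdot\nabla,\qquad\eta=Cy_*^2\min\{|R|^2,1\},
\]
for a real divergence-free vector field $X$ with $\|X\|_{C^m}\lesssim1+|R|/\tau$ for every $m$. We choose $y_*$ so that $\eta\le\frac12$.

Conjugation by the unitary operator $\Theta(\re r)$ turns $A(\re r)$ into $A$. It turns $X$ into another real divergence-free field with the same bounds. Lemma \ref{lem:magnetic} below and the inequality $\cE_k\le kN^2$ then yield
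\[
\tr(P\mathcal A)\ge(1-\eta)\cE_k-Ck\Big(N+\frac{|R|^2}{\tau^2}\Big)\ge\cE_k-Ck\Big(N^2|R|^2+N+\frac{|R|^2}{\tau^2}\Big).
\]
Since $\E|R_t|^2\lesssim\tau=1/N$, the last bracket has expectation $O(N)$. Taking expectations in \eqref{eq:logpsi} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
For real $z$, define
\[
\tilde D_k(z)=\liminf_{T\to\infty,\ T\in\mathbb N}\Big(-\cE_k-\frac1T\,\E\log\|U_{0,T}e_1\wedge\dots\wedge U_{0,T}e_k\|\Big).
\]
By Theorem \ref{thm:met}, $\tilde D_k\ge D_k$. Let $\mathcal Z$ be the set of $z>0$ for which $\sup_{k\ge2}\tilde D_k(z)/(k^{1+1/d}\log k)=\infty$. Then \eqref{eq:weylsum} holds outside $\mathcal Z$.

To estimate the size of $\mathcal Z$, consider on $\mathcal O$ the function
\[
\varphi_{k,T}(z)=\frac{T^{-1}\E\log\|\psi_T(z)\|+\cE_k}{C_1kN}-1 .
\]
At $z=0$, equation \eqref{eq:frame} is $dv=-Av\,dt$, so $\varphi_{k,T}(0)=-1$. By Proposition \ref{prop:upper}, $\varphi_{k,T}\le0$.

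The logarithm of the norm of a holomorphic function is subharmonic. By Lemma \ref{lem:frame}.2 and Fatou's lemma, $\varphi_{k,T}$ is therefore subharmonic. For real $z$, Lemma \ref{lem:frame}.3 gives
\[
\liminf_{T\to\infty,\ T\in\mathbb N}\big(-\varphi_{k,T}(z)\big)=1+\frac{\tilde D_k(z)}{C_1kN}.
\]
In particular $\mathcal Z$ is a Borel set.

Let $\beta>0$, and let $\pi$ be a measure on a compact interval $J\subset(0,z_*)$ that gives mass at most $s^\beta$ to every ball of radius $s$. By Lemma \ref{lem:potential} below and Fatou's lemma,
\[
\int_J\exp\Big(\frac{c\,\tilde D_k(z)}{C_1kN}\Big)\,\pi(dz)\le C,
\]
with $c,C>0$ independent of $k$. Thus $\tilde D_k$ is finite $\pi$-almost everywhere, and it exceeds $2c^{-1}C_1kN\log k$ on a set of measure at most $Ck^{-2}$. Since $N\lesssim k^{1/d}$, the Borel--Cantelli lemma gives $\pi(\mathcal Z)=0$. By Frostman's lemma \cite[Theorem 8.8]{Mat95}, $\mathcal Z\cap J$ has zero $\beta$-dimensional Hausdorff measure. As $\beta$, $J$ and $z_*$ are arbitrary, $\mathcal Z$ has dimension zero.

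Finally, let $z\notin\mathcal Z$, let $k$ be large, and put $m=\lceil k^{1-\frac1{2d}}\sqrt{\log k}\,\rceil$. The $\ell_j$ are nondecreasing and the deficits are nonnegative. Averaging $\ell_j$ over $k-m<j\le k$ and over $k<j\le k+m$, we obtain
\[
\mu_{k-m}-\frac{D_{k-m}}m\le\ell_k\le\mu_{k+m}+\frac{D_{k+m}}m .
\]
By Proposition \ref{prop:pdo}.1, $|\mu_{k\pm m}-\mu_k|\lesssim mk^{\frac2d-1}+k^{\frac1d}$. Together with \eqref{eq:weylsum}, this gives the stated remainder.
\end{proof}

\subsection{Two auxiliary estimates}\label{sec:aux}

The first lemma says that an imaginary drift has no effect, at first order in the drift, on the sum of the lowest eigenvalues. We use the IMS localisation formula \cite{CFKS87} in the frequency variable.

\begin{lemma}\label{lem:magnetic}
There are $m_0\in\mathbb N$ and $C>0$ with the following property. Let $X$ be a smooth real divergence-free vector field, and let $P$ be a projection of rank $k$ with range in $H^1$. Then
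\[
\tr\big(P(A-iX\cdot\nabla)\big)\ge\cE_k-Ck\big(\sqrt{\mu_k}+\|X\|_{C^{m_0}}^2\big).
\]
\end{lemma}

\begin{proof}
Write $V=iX\cdot\nabla$ and $N=\sqrt{\mu_k}$. The operators $V$ and $[\Lambda,[\Lambda,V]]$ belong to $\Psi^1$ and depend linearly and continuously on $X$. So for a suitable $m_0$, and with $a=\|X\|_{C^{m_0}}$,
\[
\|\Lambda^{-1/2}V\Lambda^{-1/2}\|+\|\Lambda^{-1/2}[\Lambda,[\Lambda,V]]\Lambda^{-1/2}\|\le C_0a .
\]
Let $w=K_0(1+a)$, where $K_0\ge4(1+C_0)$ is a large constant. If $w>N/4$, then $\cE_k\le kN^2\le16kw^2$ and $A-V\ge\Lambda^2-C_0a\Lambda\ge-Ca^2$, and the claim follows. So we assume $w\le N/4$.

Take smooth real functions $\zeta_1,\zeta_2,\zeta_3$ with $\sum_i\zeta_i^2=1$, supported in $(-\infty,-1]$, $[-2,2]$ and $[1,\infty)$ respectively. Put $h_i(\rho)=\zeta_i((\rho-N)/w)$ and $Z_i=h_i(\Lambda)$. Then
\[
V=\sum_iZ_iVZ_i+\frac12\sum_i[Z_i,[Z_i,V]] .
\]
In the basis $(e_j)$, the matrix of $[Z_i,[Z_i,V]]$ is that of $[\Lambda,[\Lambda,V]]$, multiplied entrywise by the square of the divided difference
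\[
\frac{h_i(\rho)-h_i(\rho')}{\rho-\rho'}=\int_0^1\!\!\int_\R\omega_i(s)\,e^{is\vartheta\rho}\,e^{is(1-\vartheta)\rho'}\,ds\,d\vartheta .
\]
Here $h_i'(\rho)=\int\omega_i(s)e^{is\rho}ds$ and $\|\omega_i\|_{L^1}\lesssim w^{-1}$. The formula shows that each multiplication by the divided difference increases operator norms by a factor of at most $Cw^{-1}$. Hence $\frac12\sum_i[Z_i,[Z_i,V]]\le Caw^{-2}\Lambda\le\Lambda$ if $K_0$ is large. It follows that
\[
A-N^2-V\ge\sum_iZ_i\mathcal HZ_i,\qquad\mathcal H=\Lambda^2-N^2-(\Lambda+V),\qquad\pm(\Lambda+V)\le\frac w4\Lambda .
\]

We treat the three terms in turn.
\begin{itemize}
\item For $\rho\le N-w$ we have $\rho^2-N^2\le-wN$, so $Z_1\mathcal HZ_1\le0$. Also $\langle Ve_j,e_j\rangle=0$, because $e_j$ is real and $X$ is divergence-free. Only indices $j\le k$ meet the support of $h_1$. Therefore
\[
\tr(PZ_1\mathcal HZ_1)\ge\tr(Z_1\mathcal HZ_1)\ge\sum_{j\le k}(\mu_j-N^2-N)=\cE_k-kN^2-kN .
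\]
\item The operator $Z_2\mathcal HZ_2$ has norm $O(wN)$. By Proposition \ref{prop:pdo}.1 it has rank $O(wN^{d-1})$. So $\tr(PZ_2\mathcal HZ_2)\ge-Cw^2N^d\ge-C'w^2k$.
\item For $\rho\ge N+w$ we have $\rho^2-N^2\ge w\rho$, so $Z_3\mathcal HZ_3\ge0$.
\end{itemize}
Adding the three bounds and using $\tr P=k$ gives the claim.
\end{proof}

The second lemma is a form of the classical exponential integrability of subharmonic functions.

\begin{lemma}\label{lem:potential}
Let $J\subset\mathcal O$ be compact and let $\beta>0$. Let $\pi$ be a measure on $J$ that gives mass at most $s^\beta$ to every ball of radius $s$. Then there are $c,C>0$ such that $\int_Je^{-c\varphi}\,d\pi\le C$ for every subharmonic $\varphi\le0$ on $\mathcal O$ with $\varphi(0)=-1$.
\end{lemma}

\begin{proof}
These functions form a bounded subset of $L^1_{loc}(\mathcal O)$, by \cite[Theorem 4.1.9]{Hor83}. Choose an open set $\mathcal O'$ with $J\subset\mathcal O'\Subset\mathcal O$. Let $\gamma$ be the restriction to $\mathcal O'$ of the Riesz measure of $\varphi$. Its total mass $|\gamma|$ is at most a constant $C_2$ that does not depend on $\varphi$.

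On $\mathcal O'$ we have $\varphi(z)=h(z)+\int\log|z-\zeta|\,\gamma(d\zeta)$ with $h$ harmonic. The function $h$ is bounded in $L^1(\mathcal O')$, and therefore bounded on $J$, uniformly in $\varphi$. This settles the case $\gamma=0$. Otherwise Jensen's inequality gives, for $z\in J$,
\[
e^{-c\varphi(z)}\lesssim\int|z-\zeta|^{-c|\gamma|}\,\frac{\gamma(d\zeta)}{|\gamma|}\le1+\int|z-\zeta|^{-cC_2}\,\frac{\gamma(d\zeta)}{|\gamma|}.
\]
If $cC_2<\beta$, then $\int|z-\zeta|^{-cC_2}\,\pi(dz)$ is bounded uniformly in $\zeta$. The claim follows by Fubini's theorem.
\end{proof}

\section{Completeness of the Oseledets spaces}\label{sec:complete}

\begin{assumption}\label{ass}
The vector fields satisfy \eqref{eq:iso}, and the amplitude $z>0$ satisfies \eqref{eq:weylsum}.
\end{assumption}

By Theorem \ref{thm:weyl}, the second condition holds for every $z\notin\mathcal Z$. Under it the $\ell_k$ are finite and tend to infinity, so there are infinitely many gap indices. Let $P_k(t)$ be the projection onto $\sF_k(t)$, and let $Q(t)$ be the projection onto
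\begin{equation}\label{eq:Sinf}
\sS_\infty(t)=\bigcap_k\sS_k(t)=\Big\{v\in H:\ \lim_{s\to-\infty}\frac1{|s|}\log\|U^*_{s,t}v\|=-\infty\Big\}.
\end{equation}
These processes are stationary and adapted. Along the gap indices, $1-P_k(t)$ decreases strongly to $Q(t)$. We abbreviate $P_k=P_k(0)$ and $Q=Q(0)$.

\begin{thm}\label{thm:complete}
Under Assumption \ref{ass}, the following hold almost surely.
\begin{enumerate}
\item The union of the spaces $\sF_k(0)$ is dense in $H$.
\item For every $u\in H\setminus\{0\}$ there is $k$ such that $\lim_{t\to\infty}t^{-1}\log\|U_{0,t}u\|=-\ell_k$.
\end{enumerate}
\end{thm}

\begin{proof}
\textit{1.} We have to show that $Q=0$. Proposition \ref{prop:energy} below, which rests on Propositions \ref{prop:sparse} and \ref{prop:flux}, states that $\E\tr(AQ)<\infty$. By the ergodic theorem, almost surely
\[
\lim_{T\to\infty}\frac1T\int_{-T}^0\tr(AQ(s))\,ds=\E\tr(AQ)<\infty .
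\]
Fix a path for which this holds. Let $v\in\sS_\infty(0)$ and $v_s=U^*_{s,0}v$. By the cocycle property, $v_s\in\sS_\infty(s)$. So Proposition \ref{prop:cocycle}\,b) gives
\[
\frac d{ds}\|v_s\|^2=2\langle Av_s,v_s\rangle\le2\tr(AQ(s))\,\|v_s\|^2 .
\]
Gronwall's lemma yields $\|v_{-T}\|\ge\|v\|\exp\big(-\int_{-T}^0\tr(AQ(s))\,ds\big)$. This is compatible with \eqref{eq:Sinf} only if $v=0$.

\textit{2.} Assumption \ref{ass} is unchanged when $\sigma_0$ is replaced by $-\sigma_0$. Thus part 1 applies to the time-reversed equation of Proposition \ref{prop:cocycle}\,c). For that equation, the space \eqref{eq:Sinf} at time $0$ consists of those $u$ for which $t^{-1}\log\|U_{0,t}u\|\to-\infty$. This space is therefore trivial, and Theorem \ref{thm:met} gives the claim.
\end{proof}

This proves part 2 of the theorem in the introduction.

\begin{rmk}
Theorem \ref{thm:complete} implies that, almost surely, all the operators $U_{0,t}$ are injective. It also shows that no scalar can keep moving to finer and finer scales. Indeed, by \eqref{eq:volume} with $k=1$, almost surely and for every nonzero solution of \eqref{eq:main},
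\[
\lim_{T\to\infty}\frac1T\int_0^T\frac{\|\nabla u_t\|^2}{\|u_t\|^2}\,dt\in\Big\{-\frac{\lambda_k}\kappa:\ k\ge1\Big\}\subset[0,\infty).
\]
\end{rmk}

Assumption \ref{ass} is in force until the end of Section \ref{sec:energy}. We start by showing that $Q$ is sparse.

\begin{prop}\label{prop:sparse}
For every $q>d-1$ we have $\E\tr(\Lambda^{-q}Q)<\infty$.
\end{prop}

\begin{proof}
Let $k$ be a gap index. Apply \eqref{eq:volume} to a basis of $\sF_k(0)$. Theorem \ref{thm:met} and the ergodic theorem give
\[
\E\tr(AP_k)=\ell_1+\dots+\ell_k=\cE_k+D_k .
\]
Since $\tr P_k=k$ and $1-P_k\ge Q$,
\begin{align*}
\tr(AP_k)-\cE_k&=\sum_{j\le k}(\mu_k-\mu_j)\langle(1-P_k)e_j,e_j\rangle+\sum_{j>k}(\mu_j-\mu_k)\langle P_ke_j,e_j\rangle\\
&\ge\frac{\mu_k}2\sum_{j:\ \mu_j\le\mu_k/2}\langle Qe_j,e_j\rangle .
\end{align*}
By the last step in the proof of Theorem \ref{thm:weyl}, the bound \eqref{eq:weylsum} implies $\ell_k\sim c_M^2k^{2/d}$. So $\ell_{2k}>\ell_k$ for large $k$, and the interval $[k,2k)$ contains a gap index.

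For every large $L$ we can thus choose a gap index $k$ with $2L^2\le\mu_k\le CL^2$. Then \eqref{eq:weylsum} gives
\[
\E\tr\big(\mathbf 1_{[1,L]}(\Lambda)Q\big)\le\frac{2D_k}{\mu_k}\lesssim L^{d-1}\log L .
\]
The claim follows by summing over dyadic values of $L$.
\end{proof}

\subsection{A consequence of stationarity}

For a real function $f\in\mathcal S^m$, define the symmetric operator
\[
\mathcal Lf=[f(\Lambda),B_0]+\frac12\sum_{j=1}^n[[f(\Lambda),B_j],B_j]\ \in\Psi^m .
\]

\begin{prop}\label{prop:flux}
Let $p>d-1$, and let $f\in\mathcal S^{-p}$ be real and nonincreasing. Then $Q(\mathcal Lf)Q$ has integrable trace norm, and
\[
\E\tr\big(Q(\mathcal Lf)Q\big)\ge0 .
\]
\end{prop}

\begin{proof}
Assume first that $f$ has compact support. Then $F=f(\Lambda)$ and $\mathcal Lf$ are smoothing operators of finite rank.

Let $k$ be a gap index and write $P_t=P_k(t)$. The space $\sF_k(0)=U_{-1,0}\sF_k(-1)$ consists of smooth functions and is independent of the increments of $W$ after time $0$. Hence, for $t\ge0$, $P_t$ projects onto the span of $k$ linearly independent, smooth, adapted solutions of \eqref{eq:norm}. When the spanning vectors move by a linear operator $\mathcal B$, the projection moves by $(1-P)\mathcal BP+P\mathcal B^*(1-P)$. For skew-symmetric $\mathcal B$ this equals $[\mathcal B,P]$. The Stratonovich chain rule therefore gives
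\[
dP=(2PAP-AP-PA)\,dt+z^2[B_0,P]\,dt+z\sum_j[B_j,P]\circ dW^j .
\]

Put $f_i=f(\sqrt{\mu_i})$ and $P_{ij}=\langle Pe_j,e_i\rangle$. Using $P_{ii}=\sum_j|P_{ij}|^2$ and then symmetrising in $i,j$, we find
\begin{equation}\label{eq:sorting}
\tr\big(F(2PAP-AP-PA)\big)=2\sum_{i,j}|P_{ij}|^2f_i(\mu_j-\mu_i)=\sum_{i,j}|P_{ij}|^2(f_i-f_j)(\mu_j-\mu_i)\ge0 .
\end{equation}
The sums converge absolutely because $\tr(AP)<\infty$. The sign comes from the monotonicity of $f$.

Next, $\tr(F[B_j,P])=\tr([F,B_j]P)$. Passing to It\^o form and using \eqref{eq:sorting}, we obtain
\[
\tr(FP_1)-\tr(FP_0)\ge z^2\int_0^1\tr(P_t\,\mathcal Lf)\,dt+z\sum_j\int_0^1\tr([F,B_j]P_t)\,dW^j_t .
\]
Both integrands are bounded by deterministic constants. The left-hand side has mean zero by stationarity, so $\E\tr(P_k\,\mathcal Lf)\le0$.

The operator $\mathcal Lf$ is a sum of commutators with smoothing operators of finite rank, so it has trace zero. Hence $\E\tr((1-P_k)\mathcal Lf)\ge0$. Letting $k\to\infty$ along the gap indices proves the claim, by dominated convergence.

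Now let $f\in\mathcal S^{-p}$ be general, and note that $f\ge0$. Fix $q\in(d-1,p)$. For every $F\in\Psi^{-q}$, the trace norm of $QFQ$ is at most
\[
\|\Lambda^{q/2}F\Lambda^{q/2}\|\,\tr(\Lambda^{-q}Q),
\]
which is integrable by Proposition \ref{prop:sparse}. Let $\zeta\ge0$ be smooth, nonincreasing and compactly supported on $[0,\infty)$, with $\zeta=1$ on $[0,1]$. The functions $f\zeta(\cdot/L)$ are nonincreasing, have compact support, and converge to $f$ in $\mathcal S^{-q}$ as $L\to\infty$. By Proposition \ref{prop:pdo}, their images under $\mathcal L$ converge to $\mathcal Lf$ in $\Psi^{-q}$. So the inequality passes to the limit.
\end{proof}

\subsection{Finite energy of the complement}\label{sec:energy}

Let $\mathcal G=-\tilde\sigma_0+\frac12\sum_{j=1}^n\tilde\sigma_j^2$. By Proposition \ref{prop:pdo}, $\mathcal Lf$ has principal symbol $\mathcal G(f(|\xi|))$. For $\phi\in C^2(\R)$ we have
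\begin{equation}\label{eq:ab}
\mathcal G\big(\phi(\log|\xi|)\big)=\mathsf a\,\phi''(\log|\xi|)+\mathsf b\,\phi'(\log|\xi|),\qquad
\mathsf a=\frac12\sum_{j=1}^n(\tilde\sigma_j\log|\xi|)^2,\quad\mathsf b=\mathcal G\log|\xi| .
\end{equation}
The functions $\mathsf a\ge0$ and $\mathsf b$ are smooth and homogeneous of degree zero in $\xi$. In particular,
\[
\mathcal G|\xi|^{-p}=-p(\mathsf b-p\,\mathsf a)|\xi|^{-p},
\]
so \eqref{eq:iso} implies $\mathsf b-(d-1)\mathsf a>0$. By compactness of the unit cotangent bundle, we can fix $p>d-1$ and $c_0>0$ with
\begin{equation}\label{eq:drift}
\mathsf b-p\,\mathsf a\ge c_0 .
\end{equation}

\begin{prop}\label{prop:energy}
For every $m\in\R$ we have $\E\tr(\Lambda^mQ)<\infty$.
\end{prop}

\begin{proof}
We claim that, for $m>-p$ with $m\neq0$,
\begin{equation}\label{eq:step}
\E\tr(\Lambda^{m-1}Q)<\infty\quad\Longrightarrow\quad\E\tr(\Lambda^mQ)<\infty .
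\end{equation}
This is enough. Indeed, by Proposition \ref{prop:sparse} we can start from $m-1=-q$ with a non-integer $q\in(d-1,p)$, and then iterate.

To prove \eqref{eq:step}, define for $L\ge1$
\[
g_L(\rho)=\rho^m\Big(1+\frac\rho L\Big)^{-m-p},\qquad f_L(\rho)=\int_\rho^\infty g_L(s)\,\frac{ds}s .
\]
For each $L$, the functions $f_L$ and $g_L$ belong to $\mathcal S^{-p}$, and $f_L$ is decreasing. Moreover
\begin{equation}\label{eq:logder}
\frac{\rho\,g_L'(\rho)}{g_L(\rho)}=m-(m+p)\frac\rho{L+\rho}\ge-p .
\end{equation}

Since $m+p>0$, the family $\{g_L\}_{L\ge1}$ is bounded in $\mathcal S^m$. The same is true of $\{f_L\}$ if $m<0$, and of $\{f_L-f_L(1)\}$ if $m>0$. The map $\mathcal L$ annihilates constants. Hence the symmetric operators
\[
\mathcal Lf_L+c_0\,g_L(\Lambda),\qquad L\ge1,
\]
form a bounded subset of $\Psi^m$. By \eqref{eq:ab}, \eqref{eq:drift} and \eqref{eq:logder}, their principal symbols are
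\[
-g_L(\rho)\Big(\mathsf b+\mathsf a\,\frac{\rho\,g_L'(\rho)}{g_L(\rho)}-c_0\Big)\le0,\qquad\rho=|\xi|\ge1 .
\]
The sharp G\aa rding inequality gives $\mathcal Lf_L+c_0g_L(\Lambda)\le C\Lambda^{m-1}$, with $C$ independent of $L$.

By the hypothesis in \eqref{eq:step}, the range of $Q$ lies almost surely in the domain of $\Lambda^{(m-1)/2}$. We evaluate the last inequality on an orthonormal basis of this range, sum, and take expectations. By Proposition \ref{prop:flux},
\[
c_0\,\E\tr(g_L(\Lambda)Q)\le C\,\E\tr(\Lambda^{m-1}Q)-\E\tr\big(Q(\mathcal Lf_L)Q\big)\le C\,\E\tr(\Lambda^{m-1}Q).
\]
As $L\to\infty$, $g_L(\rho)$ increases to $\rho^m$. Monotone convergence proves \eqref{eq:step}.
\end{proof}

\subsection{Examples}\label{sec:examples}

We verify \eqref{eq:iso} for two standard classes of flows. In both cases $\sigma_0=0$.

\medskip
1. \ \emph{Isotropic flows on spheres} (cf.\ \cite{BH86,Rai99}). Let $M=\mathbb S^d$. Suppose that the covariance $\sum_j\sigma_j(x)\otimes\sigma_j(y)$ is invariant under isometries, and that not all the $\sigma_j$ are Killing fields. For instance, the $\sigma_j$ may form an orthonormal basis of any eigenspace, other than the first, of the Hodge Laplacian on divergence-free fields.

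The operator $\mathcal G$ depends only on the covariance, and isometries act transitively on the unit cotangent bundle. So $\mathsf a$ and $\mathsf b$ in \eqref{eq:ab} are constants. We have $\mathsf a>0$, since $\tilde\sigma|\xi|$ vanishes identically only for Killing fields. The lifts $\tilde\sigma_j$ preserve the Liouville measure, and hence
\[
\int_\R\big(\mathsf a\,\phi''(s)+\mathsf b\,\phi'(s)\big)e^{d\cdot s}\,ds=0\qquad\text{for all }\phi\in C_c^\infty(\R).
\]
This gives $\mathsf b=d\,\mathsf a$. Therefore $\mathsf b-(d-1)\mathsf a=\mathsf a>0$, which is \eqref{eq:iso}. The argument applies to every compact rank-one symmetric space of dimension at least two.

\medskip
2. \ \emph{Kraichnan flows on tori.} Let $M=\R^d/2\pi\mathbb Z^d$, and let $q\ge0$ be a finitely supported function on $\mathbb Z^d\setminus\{0\}$. Take the vector fields
\[
\sqrt{2q(l)}\;\mathbf n\cos(l\cdot x),\qquad\sqrt{2q(l)}\;\mathbf n\sin(l\cdot x),
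\]
where $\mathbf n$ runs through an orthonormal basis of $l^\perp$. On functions of $\xi$ alone, a direct computation gives
\[
\mathcal G=\sum_lq(l)\Big(|\xi|^2-\frac{(l\cdot\xi)^2}{|l|^2}\Big)(l\cdot\nabla_\xi)^2 .
\]
Put $w_l=q(l)|l|^2$ and $t_l=l\cdot\xi/(|l||\xi|)$. Then \eqref{eq:iso} reads
\begin{equation}\label{eq:torus}
\sum_lw_l\,(1-t_l^2)\big((d+1)t_l^2-1\big)<0\qquad\text{for all }\xi\ne0 .
\end{equation}
For a uniformly distributed direction $l/|l|$, the mean of $(1-t^2)((d+1)t^2-1)$ is $-\frac{d-1}{d(d+2)}$. By convergence of Riemann sums, \eqref{eq:torus} holds for $q(l)=q_0(|l|/L)$ with $L$ large, whenever $q_0\ge0$ is continuous, compactly supported and not identically zero.

If $d=2$ and $q$ is invariant under rotation by a right angle, then \eqref{eq:torus} is equivalent to
\[
\Big|\sum_lw_l\,e^{4i\arg l}\Big|<\frac13\sum_lw_l .
\]
This holds when $q$ is the indicator of the shell $|l|^2=5$. It also holds when $q=1$ on $|l|^2=1$, $q$ takes a constant value in $(\frac14,1)$ on $|l|^2=2$, and $q=0$ elsewhere. It fails for the four-mode flow of \cite{CC25}, to which only Theorem \ref{thm:weyl} applies.

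\begin{rmk}
The left-hand side of \eqref{eq:iso} is additive over independent noises and quadratic in their amplitudes. So on a torus or a sphere, any flow of the form \eqref{eq:main}, with any drift $\sigma_0$, satisfies \eqref{eq:iso} after one adds a sufficiently strong independent copy of one of the admissible noises above.
\end{rmk}

\end{document}
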